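\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dl}{\,\frac{d\ell}{\ell}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Vertical versus horizontal Sobolev spaces at the endpoint}
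\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
F\"assler and Orponen proved that the horizontal Sobolev space $S^p_{2\alpha}(\He^n)$ embeds in the vertical Sobolev space $V^p_\alpha(\He^n)$ for $1<p<\infty$, and asked what happens for $p=1$. We give a sharp answer for one horizontal derivative. The $\frac12$-order vertical derivative of a function of bounded variation exists almost everywhere, and belongs to the Lorentz space $L^{1,2}$ if $n\geq2$, and to $L^{1,4}$ if $n=1$. Neither exponent can be lowered.

The result implies both endpoint vertical versus horizontal inequalities of Naor and Young, which are not used in the proof of the embedding. The method also confirms their conjecture on the growth of the Lafforgue--Naor constant in $\He^1$ as $p\to1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How regular in the vertical direction is a function on the Heisenberg group $\He^n$, if its horizontal gradient $\nabla f$ is merely integrable? The notation is explained in Section \ref{s:prelim}. For $1<p<\infty$ and $\alpha\geq0$, F\"assler and Orponen \cite[Theorem 1.2]{FO} proved the continuous inclusion $S^p_{2\alpha}(\He^n)\subset V^p_\alpha(\He^n)$. Its basic case $\alpha=\frac12$ amounts to the estimate $\|T^{1/2}f\|_p\lesssim_p\|\nabla f\|_p$, where
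\begin{equation}\label{pv}
T^{1/2}f(z,t):=\lim_{\delta\to0}\int_{|h|>\delta}\frac{f(z,t+h)-f(z,t)}{|h|^{3/2}}\,dh.
\end{equation}
They posed the case $p=1$ as an open problem.

Calder\'on--Zygmund theory suggests a weak type estimate, and in Euclidean space one could expect no more. Indeed, if $B\subset\R^d$ is a ball, then $(-\triangle)^{1/2}1_B$ blows up like the inverse distance to $\partial B$, so it lies in no Lorentz space $L^{1,q}$ with $q<\infty$. The vertical derivative does better, by an amount which depends on the dimension. Set
\[ q_1:=4\qquad\text{and}\qquad q_n:=2\quad\text{for }n\geq2. \]

\begin{thm}\label{main}
Let $f\in\BV(\He^n)$. Then the limit \eqref{pv} exists almost everywhere, and
\begin{equation}\label{mainIneq}
\|T^{1/2}f\|_{L^{1,q}(\He^n)}\lesssim_n\|\nabla f\|
\end{equation}
for $q=q_n$. Here $\|\nabla f\|$ is the total horizontal variation of $f$. No such inequality holds with $q<q_n$.
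\end{thm}

In particular, the strong $L^1$ estimate is false. Applying the theorem to $T^kf$ covers the orders $\alpha=k+\frac12$, $k\in\mathbb N$. We do not treat other fractional orders.

Our second result concerns exponents close to $1$. Write $D_hf(z,t):=f(z,t+h)-f(z,t)$.

\begin{thm}\label{conj}
There is an absolute constant $C$ such that
\begin{equation}\label{conjIneq}
\Big(\int_0^\infty\|D_hf\|_p^2\,\frac{dh}{h^2}\Big)^{1/2}\leq\frac{C}{(p-1)^{1/4}}\|\nabla f\|_p,\qquad 1<p\leq2,\ f\in C_c^\infty(\He^1).
\end{equation}
\end{thm}

This is \cite[Conjecture 1.4]{NY2}. The bound known previously has $(p-1)^{1/2}$ in the denominator \cite[Theorem 1.3]{NY2}.

We prove \eqref{mainIneq} for test functions in Section \ref{s:main}, and for $\BV$ functions in Section \ref{s:pointwise}. Section \ref{s:poincare} contains the sharpness of $q_n$ and the proof of Theorem \ref{conj}.

\subsection{Connections to previous work}

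\subsubsection{Vertical versus horizontal Poincar\'e inequalities}
These inequalities originate in the work of Austin--Naor--Tessera \cite{ANT} and Lafforgue--Naor \cite{LN}. Ryoo \cite{Ry} extended them to nilpotent groups for $p>1$, with fractional versions on Carnot groups. The closest results to ours are due to Naor and Young, who proved that
\begin{equation}\label{NY}
\Big(\int_0^\infty\Big(\frac{\|D_hf\|_1}{\sqrt h}\Big)^q\,\frac{dh}{h}\Big)^{1/q}\lesssim\|\nabla f\|_1,\qquad f\in C_c^\infty(\He^n),
\end{equation}
holds with $q=q_n$. See \cite[Theorem 35]{NY1} for $n\geq2$ and \cite[Theorem 1.1]{NY2} for $n=1$. Related estimates for intrinsic Lipschitz graphs are in \cite{CLY1,CLY2}.

In \eqref{NY}, each scale is integrated over $\He^n$ separately, whereas $T^{1/2}f$ adds up all the scales at each point. We will see that \eqref{mainIneq} implies \eqref{NY} in a few lines. Since our argument uses neither \eqref{NY} nor corona decompositions, it also gives a short proof of \eqref{NY}. We do rely on the counterexample in \cite{NY2} for the sharpness of $q_1=4$.

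\subsubsection{Weak type estimates}
Dimension-free weak type $(1,1)$ bounds for Riesz transforms were recently found in $\R^d$ \cite{OSS} and in stratified groups \cite{MWZ}. These improve the constant, while Theorem \ref{main} improves the target space. We know of no earlier bound for $T^{1/2}f$ with a finite Lorentz exponent.

\subsubsection{Sources of the method}
Averaging a vector field lowers its $L^1$ norm unless its values are aligned. This principle was used for endpoint Sobolev inequalities in \cite{ASW,St}. Measuring the failure of monotonicity on horizontal lines goes back to \cite{CK,CKN}. Two ideas come from Naor and Young: using a symplectic pair transversal to the normal when $n\geq2$ \cite{NY1}, and using boxes of variable aspect ratio when $n=1$ \cite{NY2}. Proposition \ref{riccati} is an averaged form of a Riccati equation along characteristic curves; compare the Codazzi-like equation of \cite{CHMY}, and the identities for Burgers' equation in \cite{GJO}. Lemma \ref{path} is modelled on optional increasing paths for two-parameter martingales \cite{Wa}.

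\section{Preliminaries}\label{s:prelim}

Implicit constants may depend on $n$. A further dependence on a parameter $k$ is shown by writing $C_k$, $O_k$ or $\lesssim_k$.

\subsection{The Heisenberg group}
We identify $\He^n$ with $\R^{2n}\times\R$, with the product
\[ (z,t)(z',t')=\big(z+z',t+t'+\tfrac12\omega(z,z')\big), \]
where $\omega$ is the standard symplectic form. For $x=(z,t)$, put $|x|=(|z|^4+t^2)^{1/4}$ and $\langle x\rangle=(1+|x|^4)^{1/4}$. We write $Z^h=(0,h)$, and abbreviate $x\cdot(\xi,0)$ to $x\xi$ for $\xi\in\R^{2n}$. With $T=\partial_t$, the left- and right-invariant horizontal fields are
\[ X_\xi=\xi\cdot\nabla_z+\tfrac12\omega(z,\xi)T,\qquad \tilde X_\xi=\xi\cdot\nabla_z-\tfrac12\omega(z,\xi)T. \]
The horizontal gradient is given by $\xi\cdot\nabla f=X_\xi f$, and $\triangle$ is the sub-Laplacian. The convolution $u*K(x)=\int u(y)K(y^{-1}x)\,dy$ satisfies
\begin{equation}\label{conv}
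X_\xi(u*K)=u*X_\xi K,\qquad (X_\xi u)*K=u*\tilde X_\xi K.
\end{equation}
If $\omega(\xi,\xi')=1$, then $[X_\xi,X_{\xi'}]=T$, and hence
\begin{equation}\label{comm}
T(u*K)=u*TK=(X_{\xi'}u)*\tilde X_\xi K-(X_\xi u)*\tilde X_{\xi'}K.
\end{equation}

A kernel is \emph{radial} if it depends only on $|z|$ and $t$. We need two classical facts \cite{Th}. First, radial kernels commute under convolution. Second, the joint spectrum of $(-iT,-\triangle)$ is carried by the points $(\tau,(2k+n)|\tau|)$, $k\geq0$, and convolution with a radial finite measure $\sigma$ is the joint spectral multiplier
\begin{equation}\label{laguerre}
\int\frac{L_k^{n-1}(|\tau||z|^2/2)}{L_k^{n-1}(0)}\,e^{-|\tau||z|^2/4}e^{-i\tau t}\,d\sigma(z,t),
\end{equation}
where $L_k^{n-1}$ is the Laguerre polynomial.

\subsection{Function spaces}
The space $\BV(\He^n)$ consists of those $f\in L^1$ for which $\nabla f$ is a finite measure. We use the coarea formula and the $(1,1)$-Poincar\'e inequality in $\BV$, see \cite{GN}.

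Let $u^*$ be the decreasing rearrangement of $u$. The Lorentz quasi-norm is
\[ \|u\|_{L^{1,q}}^q=\int_0^\infty(su^*(s))^q\,\frac{ds}s\sim_q\int_0^\infty\big(\lambda|\{|u|>\lambda\}|\big)^q\,\frac{d\lambda}\lambda. \]
These spaces increase with $q$, and $L^{1,1}=L^1$. Given a constant $C_0$, put $a_j(u):=2^{-j}u^*((C_0+1)2^{-j})$ for $j\in\Z$. Then $\|u\|_{L^{1,q}}\sim\|(a_j(u))_j\|_{\ell^q}$, and Chebyshev's inequality gives
\begin{equation}\label{rearr}
a_j(u)^2\leq2^{-j}\int_{\He^n\setminus\Omega}|u|^2\qquad\text{whenever }|\Omega|\leq C_02^{-j}.
\end{equation}

Fix an even probability density $\varphi\in C_c^\infty(-1,1)$ with $\hat\varphi\geq0$, and let $\chi=\varphi'$. For a function $\rho$ on $\R$, write $\rho^\ell(t)=\ell^{-2}\rho(t/\ell^2)$. Let $*_v$ be convolution in the $t$-variable. For a family $(v_\ell)_{\ell>0}$ of functions on $\He^n$, set
\[ \cS v:=\int_0^\infty v_\ell*_v\chi^\ell\dl. \]
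By Young's inequality and Plancherel's theorem,
\begin{equation}\label{synth}
\|\cS v\|_1\lesssim\int_0^\infty\|v_\ell\|_1\dl,\qquad\|\cS v\|_2^2\lesssim\int_0^\infty\|v_\ell\|_2^2\dl.
\end{equation}
Note that $\cS v(x)$ only involves the values $v_\ell(xZ^s)$ with $|s|\leq\ell^2$.

Let $\rho$ be either $\varphi$ or the probability density $c(1+t^2)^{-5/2}$. In both cases $\hat\rho\geq0$. On test functions, $T^{1/2}$ is a multiple of the Fourier multiplier $|\tau|^{1/2}$. Comparing multipliers therefore gives constants $c_1,c_2\neq0$ such that, for $f\in C_c^\infty$,
\begin{equation}\label{repro}
T^{1/2}f=c_1\cS v\quad\text{and}\quad f=c_2\cS(\ell v_\ell),\qquad\text{where }v_\ell:=\ell\,Tf*_v\rho^\ell.
\end{equation}
These integrals converge absolutely at every point. By Fatou's lemma, we may restrict $\ell$ to a compact interval whenever we decompose $v$.

\section{Vertical versus horizontal Sobolev spaces for $p=1$}\label{s:main}

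Here we prove the estimate of Theorem \ref{main} for test functions.

\begin{thm}\label{smooth}
If $f\in C_c^\infty(\He^n)$, then $\|T^{1/2}f\|_{L^{1,q_n}}\lesssim\|\nabla f\|_1$.
\end{thm}

\begin{remark}
The plan is as follows. We average $\nabla f$ over boxes of horizontal size $\eps\ell$ and vertical size $\ell^2$. The losses of $L^1$ norm from one scale to the next telescope, and they control the part of $\nabla f$ transversal to its local direction.

If $n\geq2$, then $T$ is a commutator of two transversal fields, and boxes with $\eps=1$ suffice. If $n=1$, we obtain a bound of the form $\eps^2+\eps^{-2}\cdot(\text{loss})$ for the squared vertical oscillation. Optimising $\eps$ separately for each size of $\nabla f$ then produces the exponent $4$.
\end{remark}

\subsection{Averages of a vector field}
Let $\Phi=c\langle x\rangle^{-8n-4}$, with $\int\Phi=1$. Smooth kernels $K$ are \emph{admissible} if
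\[ |\partial_z^\alpha\partial_t^\beta K|\leq C_{\alpha,\beta}\langle x\rangle^{-|\alpha|-2\beta}\Phi \]
for all $\alpha,\beta$, with constants independent of the scales introduced below. We also put $\|K\|:=\sup(|K|+\langle x\rangle|\nabla_zK|+\langle x\rangle^2|\partial_tK|)/\Phi$.

For an integer $m\geq0$ and $\ell>0$, write
\[ \eps=2^{-m},\qquad w=\eps\ell,\qquad K_{m,\ell}(z,t)=w^{-2n}\ell^{-2}K(z/w,t/\ell^2). \]
In the variables $(z/w,t/\ell^2)$, the form $\omega$ in the group law becomes $\eps^2\omega$. It follows that, for admissible $K$ and $|\xi|=1$, each of
\begin{equation}\label{derivs}
wX_\xi K_{m,\ell},\qquad w\tilde X_\xi K_{m,\ell},\qquad\ell^2TK_{m,\ell},\qquad\tilde X_\xi(z_iK_{m,\ell})
\end{equation}
has the form $K'_{m,\ell}$, with $K'$ admissible and $\int K'=0$.

We arrange the scales in a lattice. Fix $\ell_0\in[1,16)$. The indices are the pairs $I=(a,b)\in\Z^2$ with $a\geq b$, ordered coordinatewise, and $|I-J|$ is the $\ell^1$-distance. Put $\bi=(1,0)$, $\bj=(0,1)$, $\one=(1,1)$, and
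\[ m_I=a-b,\qquad\ell_I=\ell_04^{-a-b},\qquad w_I=\ell_02^{-3a-b},\qquad K_I=K_{m_I,\ell_I}. \]
Let $\langle(z,t)\rangle_I=\langle(z/w_I,t/\ell_I^2)\rangle$. Each pair $(m,\ell)$ comes from exactly one pair $(\ell_0,I)$, so we use the subscripts $I$ and $(m,\ell)$ interchangeably. All estimates are uniform in $\ell_0$. Integrating against $d\ell_0/\ell_0$ turns $\sum_{m_I=m}$ into $\int_0^\infty d\ell/\ell$.

\begin{lemma}\label{kernel}
If $I\leq J$, then $|\Phi_J*K_I-K_I|\lesssim2^{-|I-J|}\|K\|\Phi_I$.
\end{lemma}

\begin{proof}
Assume $\|K\|=1$ and let $\varrho=2^{-|I-J|}$. Then $\varrho^3\leq w_J/w_I\leq\varrho$ and $\ell_J/\ell_I=\varrho^2$. In the rescaled variables of $I$, the kernel $\Phi_J$ becomes a probability density $\phi$ with
\[ \phi(y)\lesssim\varrho^{-6n-4}(\varrho/|y|)^{8n+4}\leq\varrho|y|^{-8n-4},\qquad\int|y|\phi(y)\,dy\lesssim\varrho. \]
Split $\int\phi(y)[K(y^{-1}x)-K(x)]\,dy$ at $|y|=c\langle x\rangle$, with $c$ small. In the inner region, the bracket is $O(|y|\Phi(x))$ by the mean value theorem. In the outer region, $\phi\lesssim\varrho\Phi(x)$, and $\phi$ has mass $O(\varrho)$.
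\end{proof}

For $S\subset\{J:J\geq I\}$, let $\pi_S$ be the convolution product of the commuting kernels $\Phi_J$, $J\in S$. We have $\Phi_J*\Phi_I\gtrsim\Phi_I$, and by the lemma $\Phi_J*\Phi_I=(1+O(2^{-|I-J|}))\Phi_I$. Since the errors are summable, the products converge. Multiplying and telescoping, respectively, we obtain
\begin{equation}\label{products}
\pi_S\sim\Phi_I\ \text{ if }I\in S,\qquad|\pi_S*K_I-K_I|\lesssim\|K\|\sum_{J\in S}2^{-|I-J|}\Phi_I.
\end{equation}
Let $\pi_I$ be the product over $\{L:L\geq I\}$. For $I\leq J$, let $\pi_{I,J}$ be the product over $\{L:L\geq I,\ L\not\geq J\}$, and put $P_{I,J}u=u*\pi_{I,J}$. These are self-adjoint averaging operators with $P_{I,J}P_{J,L}=P_{I,L}$. Moreover $\pi_{I,J}\sim\Phi_I$ for $J\neq I$.

Now let $F$ be a non-zero finite vector-valued measure, of total variation $\|F\|$. Define
\begin{gather*}
G_I=F*\pi_I,\qquad\nu_I=G_I/|G_I|,\qquad d_{I,J}=P_{I,J}|G_J|-|G_I|,\\
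W_I=\sum_{j\geq1}2^{-j}P_{I,I+j\one}|G_{I+j\one}|,\qquad e_I=W_I-|G_I|,\\
\eta_I=\sup\Big\{|F*K_I|:\|K\|\leq1,\ \int K=0\Big\}.
\end{gather*}
Where $G_I=0$, let $\nu_I$ be any unit vector. Since $G_I=P_{I,J}G_J$, both $d_{I,J}$ and $e_I$ are non-negative. One may think of $W_I$ as the local size of $F$, of $e_I$ as the local loss of $L^1$ norm, and of $\eta_I$ as the local oscillation. Writing $d_I=d_{I,I+\one}$, we have
\begin{equation}\label{telescope}
e_I=\sum_{i\geq0}2^{-i}P_{I,I+i\one}d_{I+i\one},\qquad\sum_{m_I=m}\int d_I\leq\|F\|,
\end{equation}
because $\int d_I=\|G_{I+\one}\|_1-\|G_I\|_1$. We denote by $\nu^\perp$ the projection onto the orthogonal complement of $\nu$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] We have $0<W_I\lesssim|F|*\Phi_I$, and $W_I*\Phi_{I-k\one}\lesssim2^kW_{I-k\one}$ for $k\geq1$. Also
\[ |\log W_J(xy)-\log W_I(x)|\lesssim1+|I-J|+\log\langle y\rangle_I. \]
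The function $e_I$ is locally Lipschitz, and $|\nabla e_I|\lesssim e_I/w_I$.
\item[(b)] $|F*K_I|\lesssim\|K\|W_I$ and $|\nu_I^\perp(F*K_I)|\lesssim\|K\|\sqrt{W_Ie_I}$.
\item[(c)] If $\Theta$ is admissible and $\Theta\sim\Phi$, then $\nu_I\cdot(F*\Theta_I)\geq cW_I-Ce_I$.
\item[(d)] $\sum_{m_I=m}\int e_I\lesssim\|F\|$. If $F\in L^1$ and $\lambda>0$, then
\[ \sum_{m_I=m}\Big(\frac1\lambda\int_{\{W_I\leq\lambda\}}\eta_I^2+\int_{\{W_I>\lambda\}}e_I\Big)\lesssim\int\min\Big\{|F|,\frac{|F|^2}\lambda\Big\}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Abbreviate $G_j=G_{I+j\one}$ and $P_j=P_{I,I+j\one}$.

(a) We have $W_I\leq|F|*\pi_I$ and $W_I\sim\sum2^{-j}|G_j|*\Phi_I$. The second bound holds because $P_{I-k\one,I}W_I\leq2^kW_{I-k\one}$. Next, $\Phi_I(xy)\lesssim\langle y\rangle_I^{8n+4}\Phi_I(x)$, and $W_I$ inherits this inequality. If $|I-J|=1$, then $J+j\one\leq I+(j+1)\one$, so
\[ P_{J,J+j\one}|G_{J+j\one}|\leq P_{J,I+(j+1)\one}|G_{j+1}|\lesssim|G_{j+1}|*\Phi_I. \]
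Thus $W_J\lesssim W_I$, and the logarithmic bound follows. Finally,
\begin{equation}\label{minform}
e_I=\min_{|\nu|=1}\sum_{j\geq1}2^{-j}P_j(|G_j|-\nu\cdot G_j),
\end{equation}
and the minimum at $x$ is attained by $\nu_I(x)$. The integrands are non-negative. Placing derivatives on the factor $\Phi_I$ of the kernel of $P_j$ shows that each function $u$ in the minimum satisfies $w_I|\nabla u|+\ell_I^2|Tu|\lesssim u$.

(b) Telescoping gives
\begin{equation}\label{expand}
F*K_I=G_1*K_I+\sum_{j\geq1}G_{j+1}*\big(K_I-\pi_{I+j\one,I+(j+1)\one}*K_I\big).
\end{equation}
By \eqref{products}, the $j$th kernel in the sum is $O(4^{-j}\|K\|\Phi_I)$. This proves the first bound. For the second, use also $|\nu^\perp v|^2\leq2|v|(|v|-\nu\cdot v)$, Cauchy--Schwarz and \eqref{minform}.

(c) The tail of \eqref{expand} shows that $F*\Theta_I=G_j*\Theta_I+O(2^{-j}W_I)$. By \eqref{minform},
\[ \nu_I\cdot(G_j*\Theta_I)\geq|G_j|*\Theta_I-C2^je_I\geq c|G_I|-C2^je_I. \]
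Since $|G_I|=W_I-e_I$, it suffices to take $j$ to be a large constant.

(d) The first claim follows from \eqref{telescope}. For the second, repeat the construction for the field $(F,\lambda)$, which has one extra, constant component. We mark the resulting objects with a prime, so $G'_I=(G_I,\lambda)$ and $W_I'\leq W_I+\lambda$. The proof of (b) applies unchanged. By Jensen's inequality,
\[ 0\leq\int(|G'_I|-\lambda)\leq\int\big(\sqrt{|F|^2+\lambda^2}-\lambda\big)\leq\int\min\{|F|,|F|^2/\lambda\}. \]
So, by telescoping, $\sum\int e'_I$ obeys the required bound.

If $\int K=0$, then $(F,\lambda)*K_I=(F*K_I,0)$. The component of this vector orthogonal to $G'_I$ has length at least $\lambda|F*K_I|/|G_I'|$. Hence (b) gives $\eta_I^2\lesssim\lambda e'_I$ where $W_I\leq\lambda$. Where $W_I>\lambda$, Jensen's inequality gives $e'_I\geq(W_I^2+\lambda^2)^{1/2}-(|G_I|^2+\lambda^2)^{1/2}\gtrsim e_I$.
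\end{proof}

\subsection{Proof of the main estimate for $n\geq2$}
Fix $f\in C_c^\infty$ with $\|\nabla f\|_1=1$. Let $[a,c]$ denote the interval with endpoints $a,c$ in either order, and define
\[ \df(y,z,h):=\dist\big(f(yZ^h),[f(yz),f(y(-z))]\big),\qquad y\in\He^n,\ z\in\R^{2n},\ h\in\R. \]
Let $\mathbb E_r$ be the average in $z$ against the density $(\pi r^2)^{-n}e^{-|z|^2/r^2}$.

\begin{lemma}\label{defLemma}
For each $\varsigma\in\{-1,0,1\}$,
\[ \int_0^\infty\int_{\He^n}\mathbb E_r\df(y,z,\varsigma r^2)\,dy\,\frac{dr}{r^2}\lesssim1. \]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $u\in\BV$ be the indicator function of a set, and take $F=\nabla u$ and $m=0$. Let $H$ be the heat kernel at time $1$. It is a Schwartz function, and $u*H_I=e^{\ell^2\triangle}u$.

Since $n\geq2$, at each point $x$ we may choose orthonormal $\xi,\xi'\perp\nu_I(x)$ with $\omega(\xi,\xi')=1$. Then \eqref{comm} and Lemma \ref{basic}(b) give $|T(u*H_I)|^2\lesssim\ell^{-2}W_Ie_I$. Since $|u|\leq1$, we also have $|T(u*H_I)|^2\lesssim\ell^{-4}$ and $|F*\Phi_I|\lesssim\ell^{-1}$. By Lemma \ref{basic}(c), the last bound yields $W_I\lesssim\ell^{-1}+e_I$. Considering the cases $e_I\leq\ell^{-1}$ and $e_I>\ell^{-1}$, we find that $|T(u*H_I)|^2\lesssim\ell^{-3}e_I$.

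Let $\sigma_u$ be the joint spectral measure of $u$. By Lemma \ref{basic}(d),
\begin{equation}\label{spectral}
\int\frac{|\tau|^{1/2}}{(2k+n)^{3/2}}\,d\sigma_u(\tau,k)=c\int_0^\infty\ell^3\|Te^{\ell^2\triangle}u\|_2^2\dl\lesssim\|\nabla u\|.
\end{equation}

\emph{Step 2.} For any $u\in L^1$, put $\cN_u(z,h)=\int|u(y(z,h))-u(y)|\,dy$ and
\[ B_u(r)=\mathbb E_r\big[\cN_u(z,r^2)+\cN_u(z,-r^2)-2\cN_u(z,0)\big]. \]
For an indicator function, the integrand in $\cN_u$ equals its own square. We may therefore compute $B_u$ from \eqref{laguerre} and the formula
\[ \int_0^\infty L_k^{n-1}(y)e^{-by}y^{n-1}\,dy=\frac{\Gamma(k+n)}{k!}\frac{(b-1)^k}{b^{k+n}}. \]
The result is
\[ B_u(r)=8\int\sin^2(2s)\frac{(1-s)^k}{(1+s)^{k+n}}\,d\sigma_u(\tau,k),\qquad s:=|\tau|r^2/4. \]
Since $|1-s|/(1+s)\leq e^{-2\min\{s,1/s\}}$, the integral of the absolute value of the multiplier against $dr/r^2$ is at most a constant times
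\[ |\tau|^{1/2}\Big(\int_0^1s^{1/2}e^{-2ks}\,ds+\int_1^\infty s^{-n-3/2}e^{-2k/s}\,ds\Big)\lesssim\frac{|\tau|^{1/2}}{(k+1)^{3/2}}. \]
So \eqref{spectral} gives $\int|B_u(r)|\,dr/r^2\lesssim\|\nabla u\|$. Now $\cN_f$ is the integral over $a\neq0$ of $\cN_u$, where $u$ is the indicator of $\{f>a\}$ for $a>0$ and of $\{f\leq a\}$ for $a<0$. By the coarea formula, $\int|B_f(r)|\,dr/r^2\lesssim1$.

\emph{Step 3.} From $2\dist(b,[a,c])=|a-b|+|b-c|-|a-c|$, we get
\[ 2\int\df(y,z,h)\,dy=\cN_f(z,h)+\cN_f(z,-h)-\cN_f(2z,0). \]
The function $\phi(r)=r^{-1}\mathbb E_r\cN_f(z,0)$ is $O(1)$. For $\varsigma=0$, the integral in the lemma is $\int_0^\infty[\phi(r)-\phi(2r)]\,dr/r$. It has a non-negative integrand and telescopes, so it is $O(1)$. For $\varsigma=\pm1$, the integral differs from this one by $\frac12\int B_f(r)\,dr/r^2$.
\end{proof}

Since $n\geq2$, there are $2$-planes $\Pi\subset\R^{2n}$ on which $\omega$ vanishes. Such a plane is an abelian subgroup of $\He^n$. Let $A_r=\{z\in\Pi:r\leq|z|\leq5r\}$, and set
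\[ \beta_r(y)=\fint_{A_r}\df(y,z,0)\,dz,\qquad\beta^\pm_r(y)=\fint_{A_r}\df(y,z,\pm r^2)\,dz. \]
Averaging the normalised area of $A_r$ over the unitary rotations of $\Pi$ gives a measure dominated by a constant times the Gaussian in $\mathbb E_r$. So, by Lemma \ref{defLemma}, we can fix one plane $\Pi$ for which
\begin{equation}\label{betas}
\int_0^\infty\int(\beta_r+\beta_r^++\beta_r^-)\,dy\,\frac{dr}{r^2}\lesssim1.
\end{equation}
Let $M_\Pi$ be the centred Hardy--Littlewood maximal operator on the cosets $x\Pi$. By Fubini's theorem, it is of weak type $(1,1)$ and bounded on $L^2(\He^n)$. Put
\[ \cM=M_\Pi|\nabla f|,\qquad\cD_h=\frac{|D_hf|}{|h|^{1/2}},\qquad\vartheta(a,b)=\frac{a^2}{a+b}\quad(\vartheta(0,0)=0). \]

\begin{proposition}\label{weighted}
$\displaystyle\int_\R\int_{\He^n}\vartheta(\cD_h,\cM)\,dx\,\frac{dh}{|h|}\lesssim1$.
\end{proposition}

\begin{proof}
Let $\beta_r^*=(M_\Pi\sqrt{\beta_r})^2$, so that $\|\beta_r^*\|_1\lesssim\|\beta_r\|_1$. Fix $x$ and $h=\pm r^2$ with $D:=|D_hf(x)|>0$. Put
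\[ \delta=c\min\{r,D/\cM(x)\},\qquad\mathcal E=\beta_r(x)+\beta_r^\pm(x)+\beta_r^*(x), \]
with $c$ small. We claim that $D\delta/r\lesssim\mathcal E$. This says that $\vartheta(\cD_h,\cM)(x)\lesssim\mathcal E/r$, so the proposition will follow from \eqref{betas}.

Replacing $f$ by $-f$ if necessary, assume $f(x)=f(xZ^h)+D$. Let $J=[f(xZ^h),f(x)-D/2]$. For $z\in\Pi$, let $v(z)$ be the point of $J$ nearest to $f(xz)$, minus the midpoint of $J$. Thus $|v|\leq D/4$. The quantity
\[ \sigma(z):=D/2-|v(z)-v(-z)| \]
is the length of $J\setminus[f(xz),f(x(-z))]$. Consequently,
\begin{equation}\label{odd}
|v(z)+v(-z)|\leq\sigma(z)\leq\df(x,z,0)+\df(x,z,h),\qquad\fint_{A_r}\sigma\leq\mathcal E.
\end{equation}

Call $\xi\in\Pi$ \emph{good} if $|\xi|\leq\delta$ and, for both signs,
\[ f(x(\pm\xi))\geq f(x)-D/2,\qquad\beta_r(x(\pm\xi))\leq C\beta_r^*(x). \]
The mean of $|f(x\xi)-f(x)|$ over the disc $|\xi|\leq\delta$ is at most $\delta\cM(x)$. So, for $c$ small and $C$ large, Chebyshev's inequality shows that good points fill $9/10$ of this disc.

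Let $\xi$ be good. One of $f(x(\xi+z))$ and $f(x(\xi-z))$ is at least $\max J-\df(x\xi,z,0)$. Therefore $v(\xi+z)+v(\xi-z)\geq-\df(x\xi,z,0)$, and by \eqref{odd},
\[ v(z+\xi)-v(z-\xi)\geq-\df(x\xi,z,0)-\sigma(z-\xi). \]
Using this also for $-\xi$, and integrating, we obtain
\[ \int_{r+\delta\leq|z|\leq5r-\delta}|v(z+\xi)-v(z-\xi)|\,dz\lesssim r^2\mathcal E. \]
By a comparison of areas, every $\xi_0\in\Pi$ with $|\xi_0|\leq\delta/2$ equals $2\xi+2\xi'$ for some good $\xi,\xi'$. Hence
\[ \int_{3r/2\leq|z|\leq9r/2}|v(z+\xi_0)-v(z)|\,dz\lesssim r^2\mathcal E,\qquad|\xi_0|\leq\delta/2. \]

Let $\tilde v$ be a mollification of $v$ at scale $\delta/2$, and $A'=\{2r\leq|z|\leq4r\}$. The last estimate gives $\fint_{A'}|v-\tilde v|\lesssim\mathcal E$ and $\fint_{A'}|\nabla_z\tilde v|\lesssim\mathcal E/\delta$. By Poincar\'e's inequality on the planar annulus $A'$, we get $\fint_{A'}|v(z)-v(-z)|\,dz\lesssim r\mathcal E/\delta$. Since $D/2=\sigma(z)+|v(z)-v(-z)|$, the claim follows.
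\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth} for $n\geq2$]
Use \eqref{repro} with $\rho=\varphi$, so that $v_\ell=\ell^{-1}f*_v\chi^\ell$. Since $\int\chi=0$,
\[ |v_\ell(x)|\lesssim\fint_{|h|\leq2\ell^2}\cD_h(xZ^s)\,dh\qquad\text{for all }|s|\leq\ell^2. \]
Let $\cM_\ell(x)$ be the least median of $s\mapsto\cM(xZ^s)$ on $[-\ell^2,\ell^2]$. The function $\vartheta(a,b)$ is convex and increasing in $a$, and decreasing in $b$. Apply Jensen's inequality, and average over those $s$ with $\cM(xZ^s)\leq\cM_\ell(x)$. Proposition \ref{weighted} then gives
\[ \int_0^\infty\int\vartheta(|v_\ell|,\cM_\ell)\,dx\dl\lesssim1. \]
Write $v=v'+v''$, where $v'_\ell=v_\ell1_{\{|v_\ell|>\cM_\ell\}}$. By \eqref{synth}, $\|\cS v'\|_1\lesssim1$.

Let $\Omega_j$ be the set where the vertical maximal function of $1_{\{\cM>2^j\}}$ exceeds $1/8$. Then $|\Omega_j|\leq C_02^{-j}$. If $x\notin\Omega_j$, then $\cM_\ell(xZ^s)\leq2^j$ for all $\ell$ and $|s|\leq\ell^2$. So, outside $\Omega_j$, we have $\cS v''=\cS(v_\ell''1_{\{\cM_\ell\leq2^j\}})$. By \eqref{rearr} and \eqref{synth},
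\[ \sum_ja_j(\cS v'')^2\lesssim\int_0^\infty\int|v''_\ell|^2\sum_{2^j\geq\cM_\ell}2^{-j}\,dx\dl\lesssim\int_0^\infty\int\vartheta(|v_\ell|,\cM_\ell)\,dx\dl\lesssim1. \]
Both $\cS v'$ and $\cS v''$ are thus bounded in $L^{1,2}$.
\end{proof}

\subsection{Proof of the main estimate for $n=1$}
Fix a non-zero $f\in C_c^\infty(\He^1)$. Let $F=\nabla f=(Xf,Yf)$ and $g_I=f*\Phi_I$. We write $a\wedge b=a_1b_2-a_2b_1$ and $\curl V=XV_2-YV_1$. Thus
\[ \curl(u\nabla g)=\nabla u\wedge\nabla g+u\,Tg. \]
We first compare the gradient of an average with the average of the gradient.

\begin{lemma}\label{commute}
If $\Theta$ is radial and admissible, then
\begin{equation}\label{gradavg}
\nabla(f*\Theta_I)=F*\Theta_I+\eps^2F*K_I
\end{equation}
for a matrix $K$ of admissible kernels with integral zero. Moreover,
\begin{equation}\label{refine}
\ell\,|T(g_{m+1,\ell}-g_{m,\ell})|\lesssim2^{-m}\eta_{m,\ell}.
\end{equation}
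\end{lemma}

\begin{proof}
Let $\Psi$ be admissible with $\int\Psi=0$, and let $|\xi|=1$. Then
\[ (\xi\cdot\nabla_z\Psi)_I=w\tilde X_\xi\Psi_I+\tfrac w2T\big(\omega(z,\xi)\Psi_I\big). \]
By \eqref{conv}, \eqref{comm} and \eqref{derivs}, it follows that
\begin{equation}\label{gain}
f*(\xi\cdot\nabla_z\Psi)_I=w\,F*K_I,\qquad K\text{ admissible},\ \int K=0.
\end{equation}
Now $X_\xi(f*\Theta_I)-(X_\xi f)*\Theta_I=w\ell^{-2}f*(\omega(z,\xi)\partial_t\Theta)_I$. Also $z_i\partial_t\Theta=\partial_{z_i}\Psi$, where $\Psi(z,t)=-\int_{|z|}^\infty r\,\partial_t\Theta(r,t)\,dr$ is admissible and has integral zero. So \eqref{gain} gives \eqref{gradavg}.

Similarly, $T(\Phi_{m+1,\ell}-\Phi_{m,\ell})=\ell^{-2}\sum_i(\partial_{z_i}\Psi_i)_{m,\ell}$, with $\Psi_i=\partial_t\int_{1/2}^1z_is^{-3}\Phi(z/s,t)\,ds$. So \eqref{gain} gives \eqref{refine}.
\end{proof}

\begin{lemma}\label{local}
Let $\Theta\sim\Phi$ be radial and admissible, and let $m_I\geq m_0$, where $m_0\geq2$ is a large constant. Put
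\[ g=f*\Theta_I,\qquad U=|\nabla g|+e_I,\qquad R=\sqrt{W_Ie_I}+\eps^2\eta_I,\qquad\nu=\nu_I. \]
Then $U\sim W_I$, $|\nabla U|\lesssim U/w$ and $|Tg|\lesssim\eta_I/w$. Almost everywhere,
\begin{gather}
\nabla g=U\nu+O(R),\qquad\nabla U\wedge\nu=Tg+O(R/w),\label{loc1}\\
\nabla U\wedge\nabla g=U\,Tg+O(UR/w),\qquad\nabla Tg\wedge\nabla g=O(UR/\ell^2).\label{loc2}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $Tg$ follows from \eqref{comm}. By \eqref{gradavg}, \eqref{derivs} and Lemma \ref{basic}(b), each of the vectors
\[ \nabla g,\qquad wX\nabla g,\qquad wY\nabla g,\qquad\ell^2T\nabla g \]
has length $O(W_I)$, and its component orthogonal to $\nu$ is $O(R)$. If $m_0$ is large, Lemma \ref{basic}(c) gives $\nu\cdot\nabla g\geq cW_I-Ce_I$. Hence $U\sim W_I$, and Lemma \ref{basic}(a) gives $|\nabla U|\lesssim U/w$.

Let $c'$ be a small constant. If $e_I\geq c'W_I$, then $R\gtrsim W_I$, and \eqref{loc1} is trivial. Otherwise $\nu\cdot\nabla g\gtrsim W_I$, so $\nabla g/|\nabla g|=\nu+O(R/W_I)$. As $e_I\leq R$, the first formula in \eqref{loc1} follows. We also get $XU=\nu\cdot X\nabla g+O(R/w)$, and therefore
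\[ X\nabla g=(XU)\nu+O(R/w),\qquad Y\nabla g=(YU)\nu+O(R/w), \]
the second formula being proved in the same way. Substituting these in $Tg=X(Yg)-Y(Xg)$ completes \eqref{loc1}. Finally, \eqref{loc2} follows from \eqref{loc1} and $\nabla Tg=T\nabla g$.
\end{proof}

\begin{proposition}\label{riccati}
There is $\kappa\in(0,\frac12)$ with the following property. Let $\gamma>0$ be a smooth function on $(0,\infty)$ with $|s\gamma'(s)|\leq\kappa\gamma(s)$, and let $m\geq m_0$. Then
\[ \sum_{m_I=m}\int\gamma(W_I)\frac{\ell_I^2(Tg_I)^2}{W_I}\lesssim\sum_{m_I=m}\int\gamma(W_I)\Big(\eps^2\frac{\eta_I^2}{W_I}+\eps^{-2}e_I\Big). \]
\end{proposition}

\begin{proof}
Denote the $I$th terms on the left and right by $\mathcal A_I$ and $\mathcal B_I$. We may assume $\sum\mathcal B_I<\infty$. Then also $\sum\mathcal A_I<\infty$, since $|Tg_I|\lesssim\eta_I/w_I$. We will choose first a large integer $k$, and then $\kappa$ depending on $k$.

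Let $\bar I=I-k\one$. Fix a radial probability density $\zeta\in C_c^\infty$ which is even in $t$, and put
\[ g=g_I,\qquad\bar g=g_{\bar I}*\zeta_{\bar I}. \]
Then $\bar g=f*\Theta_{\bar I}$, where $\Theta\sim\Phi$ is radial and admissible, uniformly in $m$ and $k$. Apply Lemma \ref{local} to $g$ at $I$, and to $\bar g$ at $\bar I$. We obtain $U,R,\nu$ and $\bar U,\bar R,\bar\nu$, with $U\sim_k\bar U$. Write $R_*=R+\bar R$, $w=w_I$ and $\ell=\ell_I$.

We have $\Phi_I=K_{\bar I}$ with $\|K\|\leq C_k$. So \eqref{gradavg} and Lemma \ref{basic}(b) give
\[ |\bar\nu^\perp\nabla g|\lesssim_kR_*,\qquad|\nabla g-\nabla\bar g|\lesssim_k\eta_I+\eta_{\bar I}. \]
The first inequality, together with \eqref{loc1} for $\bar g$, yields
\begin{equation}\label{barU}
|\nabla\bar U\wedge\nabla g|\leq U|T\bar g|+C_kUR_*/w.
\end{equation}
The second shows that $\eps^2|U-\bar U|\lesssim_kR_*$. Hence $\psi:=\log(U/\bar U)$ satisfies
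\begin{equation}\label{psi}
|\psi|\lesssim_k1,\qquad|\psi|\lesssim_k\frac{R_*}{\eps^2U}.
\end{equation}

Write $\gamma=\gamma(U)$, and consider the locally Lipschitz vector field
\[ V=\gamma\psi\,\frac{Tg}U\,\nabla g. \]
Both $V$ and $\curl V$ are bounded by multiples of $\gamma U$. This function is integrable, because $U\leq C_{f,I}\Phi$ and $\kappa<\frac12$. A cutoff argument therefore gives $\int\curl V=0$. Now
\[ \curl V=\gamma\psi\curl\Big(\frac{Tg}U\nabla g\Big)+\gamma\frac{Tg}U\,\nabla\psi\wedge\nabla g+\psi\gamma'(U)\frac{Tg}U\,\nabla U\wedge\nabla g. \]
In the first term, the two main contributions cancel by \eqref{loc2}:
\[ \curl\Big(\frac{Tg}U\nabla g\Big)=\frac{(Tg)^2}U-\frac{Tg}{U^2}\nabla U\wedge\nabla g+\frac{\nabla Tg\wedge\nabla g}U=O\Big(\frac{|Tg|R}{wU}+\frac R{\ell^2}\Big). \]
For the second term, \eqref{loc2} and \eqref{barU} give
\[ \nabla\psi\wedge\nabla g=Tg+O\big(U|T\bar g|/\bar U\big)+O_k(R_*/w). \]
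The third term is $O_k(\kappa)\gamma U^{-1}|Tg|(|Tg|+R/w)$. Using \eqref{psi} and $w=\eps\ell$, we arrive at
\[ \int\gamma\frac{(Tg)^2}U\leq C\int\gamma\frac{|Tg||T\bar g|}{\bar U}+C_k\kappa\int\gamma\frac{(Tg)^2}U+C_k\int\gamma\Big(\frac{|Tg|R_*}{wU}+\frac{R_*^2}{w^2U}\Big). \]

Take $\kappa$ so small that $C_k\kappa\leq\frac14$, and that $\gamma(U)\sim\gamma(W_I)\sim\gamma(W_{\bar I})$ with constants independent of $k$. Note that $\ell^2w^{-2}R^2/W_I\lesssim\eps^{-2}e_I+\eps^2\eta_I^2/W_I$, and similarly for $\bar R$. Absorbing the factors $|Tg|$ by Cauchy--Schwarz, we find
\[ \mathcal A_I\leq C\ell^2\int W_I\,\gamma(W_{\bar I})\frac{(T\bar g)^2}{W_{\bar I}^2}+C_k(\mathcal B_I+\mathcal B_{\bar I}). \]
Let $H=\gamma(W_{\bar I})(Tg_{\bar I})^2/W_{\bar I}^2$. By Jensen's inequality and Lemma \ref{basic}(a), the last integral is at most
\[ C\int W_I\,(H*\zeta_{\bar I})=C\int H\,(W_I*\zeta_{\bar I})\leq C2^k\int HW_{\bar I}. \]
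Since $\ell^2=256^{-k}\ell_{\bar I}^2$, we conclude that
\[ \mathcal A_I\leq C\,128^{-k}\mathcal A_{\bar I}+C_k(\mathcal B_I+\mathcal B_{\bar I}), \]
with $C$ independent of $k$. Choose $k$ with $C\,128^{-k}\leq\frac12$, and sum over $I$.
\end{proof}

We will need different values of $m$ for different sizes of $W_I$. The next lemma shows that the losses $e_I$ remain summable, provided that $m$ varies slowly.

\begin{lemma}\label{path}
There is $\kappa'\in(0,\kappa/2)$ such that, for every $\kappa'$-Lipschitz function $L\colon\R\to\R$,
\[ \sum_{m_I\geq2}\int\theta_Ie_I\lesssim\|F\|_1,\qquad\text{where }\theta_I:=2^{-|m_I-L(\log_2W_I)|}. \]
\end{lemma}

\begin{proof}
Put $s_I=m_I-L(\log_2W_I)$. By Lemma \ref{basic}(a),
\begin{equation}\label{slow}
s_J(xy)=s_I(x)+m_J-m_I+O\big(\kappa'(1+|I-J|+\log\langle y\rangle_I)\big).
\end{equation}
Let $\Lambda(s)=(1+2^s)^{-1}$ and $\Xi_I=\Lambda(s_I)\in[0,1]$. We have
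\[ \Lambda(s)-\Lambda(s+1)\sim2^{-|s|},\qquad|\Lambda(s+u)-\Lambda(s)|\lesssim2^{-|s|}(2^{|u|}-1). \]
Averaging \eqref{slow} in $y$ thus gives
\[ P_{I-\bj,I}\Xi_{I-\bj}=\Lambda(s_I+1)+O(\kappa'\theta_I),\qquad P_{I-\bi,I}\Xi_{I-\bi}=\Lambda(s_I-1)+O(\kappa'\theta_I). \]
So, for $\kappa'$ small and $m_I\geq1$,
\begin{equation}\label{flow}
\Xi_I-P_{I-\bj,I}\Xi_{I-\bj}\gtrsim\theta_I,\qquad P_{I-\bi,I}\Xi_{I-\bi}-\Xi_I\gtrsim\theta_I.
\end{equation}
In the same way, if $I\leq J$ and $|m_I-m_J|\leq1$, then
\begin{equation}\label{transfer}
P_{I,J}\theta_I\lesssim2^{|I-J|/4}\theta_J.
\end{equation}

Write $d'_I=d_{I,I+\bi}$ and $d''_I=d_{I,I+\bj}$. For $m_I\geq1$, the two routes from $I$ to $I+\one$ give
\[ d'_I+P_{I,I+\bi}d''_{I+\bi}=d_I=d''_I+P_{I,I+\bj}d'_{I+\bj}. \]
The first equality also holds for $m_I=0$. Multiply the difference of the two outer expressions by $\Xi_I$, integrate, and sum over $1\leq m_I\leq m_+$. All the sums converge absolutely by \eqref{telescope}. Regroup using self-adjointness. The boundary terms at $m_+$ and $m_++1$ are non-negative, so we obtain
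\begin{multline*}
\sum_{1\leq m_I<m_+}\int d'_I\,(\Xi_I-P_{I-\bj,I}\Xi_{I-\bj})+\sum_{2\leq m_I\leq m_+}\int d''_I\,(P_{I-\bi,I}\Xi_{I-\bi}-\Xi_I)\\
\leq\sum_{m_I=0}\int d'_I+\sum_{m_I=1}\int d''_I=\sum_{m_I=0}\int d_I\leq\|F\|_1.
\end{multline*}
Letting $m_+\to\infty$ and using \eqref{flow}, we get $\sum_{m_I\geq2}\int\theta_I(d'_I+d''_I)\lesssim\|F\|_1$. By \eqref{transfer}, the same bound holds for $\sum_{m_I\geq2}\int\theta_Id_I$. Finally, \eqref{telescope} and \eqref{transfer} give $\int\theta_Ie_I\lesssim\sum_{i\geq0}2^{-i/2}\int\theta_{I+i\one}d_{I+i\one}$, and we sum over $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth} for $n=1$]
Assume $\|F\|_1=1$. Use \eqref{repro} with $\rho(t)=\int\Phi(z,t)\,dz=c(1+t^2)^{-5/2}$. Then $v_\ell=\lim_{m\to\infty}\ell\,Tg_{m,\ell}$. By \eqref{refine}, for every $m$,
\begin{equation}\label{split}
v_\ell=\ell\,Tg_{m,\ell}+\sum_{m'\geq m}r_{m',\ell},\qquad|r_{m',\ell}|\lesssim2^{-m'}\eta_{m',\ell}.
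\end{equation}
Let $\cM_m=\sup_\ell|F|*\Phi_{m,\ell}$. The boxes $B_r=\{|z|\leq2^{-m}r,\ |t|\leq r^2\}$ are symmetric and satisfy $B_rB_r\subset B_{2r}$. So the Vitali covering argument gives $|\{\cM_m>\lambda\}|\lesssim1/\lambda$, uniformly in $m$.

Fix $j\in\Z$ and $m\geq m_0$. The set
\[ \Omega=\bigcup_{m'\geq m}\{\cM_{m'}>2^{j+m'-m}\} \]
has measure at most $C_02^{-j}$. If $x\notin\Omega$, then Lemma \ref{basic}(a) gives $W_{m',\ell}(xZ^s)\leq C2^{j+m'-m}$ for all $m'\geq m$, $\ell>0$ and $|s|\leq\ell^2$. Hence $\cS v$ does not change outside $\Omega$ if we restrict the first term of \eqref{split} to $\{W_{m,\ell}\leq C2^j\}$, and $r_{m',\ell}$ to $\{W_{m',\ell}\leq C2^{j+m'-m}\}$. By \eqref{synth} and Lemma \ref{basic}(d), the restricted series contributes at most
\[ C\sum_{m'\geq m}2^{-m'}2^{(j+m'-m)/2}\lesssim\eps2^{j/2} \]
to the $L^2$ norm.

Put $a_j=a_j(T^{1/2}f)$ and $\gamma_j(s)=(2^{-j}s+2^j/s)^{-\kappa}\sim2^{-\kappa|j-\log_2s|}$. Since $2^{-j}\lesssim\gamma_j(s)/s$ for $s\leq C2^j$, we deduce from \eqref{rearr} and \eqref{synth} that
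\[ a_j^2\lesssim\eps^2+\int_0^\infty\int\gamma_j(W_{m,\ell})\frac{\ell^2(Tg_{m,\ell})^2}{W_{m,\ell}}\,dx\dl. \]
Now apply Proposition \ref{riccati}. Splitting according to the dyadic size of $W_I$, Lemma \ref{basic}(d) gives $\sum_{m_I=m}\int\gamma_j(W_I)\eta_I^2/W_I\lesssim\sum_i2^{-\kappa|i-j|}\lesssim1$. Thus
\begin{equation}\label{aj}
a_j^2\lesssim4^{-m}+4^mE_{j,m},\qquad E_{j,m}:=\int_0^\infty\int\gamma_j(W_{m,\ell})\,e_{m,\ell}\,dx\dl.
\end{equation}
Taking $m=m_0$, we see from Lemma \ref{basic}(d) that $a_j\lesssim1$. Also $\sum a_j^4<\infty$, since $T^{1/2}f\in L^1$ for test functions.

It remains to choose $m$ in terms of $j$. For a small constant $c_0$, define the $\kappa'$-Lipschitz function $L$ by
\[ 2^{-L(s)}=c_0\sup_ia_i2^{-\kappa'|s-i|}, \]
and put $m(j)=\lceil L(j)\rceil$ and $\eps_j=2^{-m(j)}$. If $c_0$ is small, then $m(j)\geq m_0$. Moreover,
\[ \eps_j\geq c_0a_j/2,\qquad\sum_j\eps_j^4\lesssim c_0^4\sum_ja_j^4. \]
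If $m(j)=m_I$ and $s=\log_2W_I$, then $|m_I-L(s)|\leq1+\kappa'|j-s|$. Since $\kappa'<\kappa/2$, it follows that $\gamma_j(W_I)\lesssim\theta_I2^{-\kappa|j-s|/2}$. Summing first in $j$ and then using Lemma \ref{path}, we get $\sum_jE_{j,m(j)}\lesssim1$.

Finally, multiply \eqref{aj} with $m=m(j)$ by $\eps_j^2$, and sum:
\[ \frac{c_0^2}4\sum_ja_j^4\leq\sum_j\eps_j^2a_j^2\leq Cc_0^4\sum_ja_j^4+C. \]
Here $C$ does not depend on $c_0$. For $c_0$ small enough, this gives $\sum a_j^4\lesssim1$.
\end{proof}

\section{Pointwise $T$-derivatives of functions of bounded variation}\label{s:pointwise}

We now prove the positive part of Theorem \ref{main}. We use \cite[Proposition 1.4]{FO} and the estimate in its proof: if $g\in W^{1,2}(\He^n)$, then $T^{1/2}g$ exists almost everywhere, and $\|T^{1/2}g\|_2\lesssim\|g\|_{W^{1,2}}$. Test functions are dense in $W^{1,1}\cap W^{1,2}$. So, by Fatou's lemma, Theorem \ref{smooth} extends to this space.

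Let $f\in\BV$ and $\mu=|\nabla f|$, with $\|\mu\|=1$. We apply the Calder\'on--Zygmund decomposition for Sobolev functions \cite{Au}. Let $\Omega_\lambda$ be the open set where the uncentred maximal function of $\mu$ exceeds $\lambda$, so that $|\Omega_\lambda|\lesssim1/\lambda$. Take a Whitney cover of $\Omega_\lambda$ by balls $B_i$ of radii $r_i$, with a subordinate partition of unity $\varphi_i$ satisfying $|\nabla\varphi_i|\lesssim1/r_i$. We arrange that large fixed dilates $B_i^*$ have bounded overlap and satisfy $\dist(B_i^*,\Omega_\lambda^c)\sim r_i$. Then $\mu(B_i^*)\lesssim\lambda|B_i|$ and $r_i\lesssim\lambda^{-1/(2n+2)}$. Put
\[ b_\lambda=\sum_i(f-f_{B_i})\varphi_i,\qquad g_\lambda=f-b_\lambda. \]
By Poincar\'e's inequality, $\|(f-f_{B_i})\varphi_i\|_1\lesssim r_i\mu(B_i^*)$. So the series converges in $\BV$, and
\[ \nabla g_\lambda=1_{\Omega_\lambda^c}\nabla f+\sum_if_{B_i}\nabla\varphi_i. \]
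The first term has density $O(\lambda)$. The second is $O(\lambda)1_{\Omega_\lambda}$, because $\sum\nabla\varphi_i=0$ on $\Omega_\lambda$, and $|f_{B_i}-f_{B_j}|\lesssim\lambda r_i$ for intersecting balls. Thus $g_\lambda$ is an integrable Lipschitz function with $\|\nabla g_\lambda\|_1\lesssim1$. In particular $g_\lambda\in W^{1,1}\cap W^{1,2}$, and
\begin{equation}\label{glambda}
\|T^{1/2}g_\lambda\|_{L^{1,q_n}}\lesssim1.
\end{equation}

Fix $\lambda_0>0$, and let $\lambda\geq\lambda_0$ and $\delta(y)=\dist(y,\Omega_{\lambda_0}^c)$. The function $b_\lambda$ vanishes outside $\Omega_{\lambda_0}$. On each $B_i^*$, the function $\delta$ is comparable to a constant, and $\delta\gtrsim r_i$. If $x\notin\Omega_{\lambda_0}$ and $y=xZ^h$, then $|h|\gtrsim\delta(y)^2$. Hence
\[ \int_{\Omega_{\lambda_0}^c}\int_\R\frac{|b_\lambda(xZ^h)|}{|h|^{3/2}}\,dh\,dx\lesssim\int_{\Omega_{\lambda_0}}\frac{|b_\lambda|}\delta\lesssim\int_{\Omega_{\lambda_0}}\min\Big\{1,\frac{\lambda^{-1/(2n+2)}}{\delta}\Big\}\,d\mu. \]
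The right hand side is finite, and tends to zero as $\lambda\to\infty$ by dominated convergence. So $T^{1/2}f$ exists almost everywhere outside $\Omega_{\lambda_0}$, and $T^{1/2}f-T^{1/2}g_\lambda\to0$ in $L^1(\Omega_{\lambda_0}^c)$.

Since $|\Omega_{\lambda_0}|\to0$ as $\lambda_0\to\infty$, we conclude that $T^{1/2}f$ exists almost everywhere, and that $T^{1/2}g_\lambda\to T^{1/2}f$ in measure. Now \eqref{mainIneq} follows from \eqref{glambda} and Fatou's lemma. \qed

\section{Vertical versus horizontal Poincar\'e inequalities}\label{s:poincare}

\subsection{The case $p=1$ and the sharpness of Theorem \ref{main}}

\begin{proposition}\label{implies}
Let $1\leq q<\infty$. If \eqref{mainIneq} holds for all $f\in\BV(\He^n)$, then \eqref{NY} holds with the same $q$.
\end{proposition}

\begin{proof}
Let $u\in\BV$ be an indicator function. The integrand in \eqref{pv} does not change sign, so $|T^{1/2}u(x)|=\int|D_su(x)||s|^{-3/2}\,ds$. Suppose $h>0$ and $u(x)\neq u(xZ^h)$. For each $s\in[0,h]$, the value $u(xZ^s)$ differs from one of these two values. Therefore $|T^{1/2}u(x)|+|T^{1/2}u(xZ^h)|\geq h^{-1/2}$, and
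\[ \|D_hu\|_1\leq2\,\big|\{|T^{1/2}u|\geq\tfrac12h^{-1/2}\}\big|. \]
Substituting $\lambda=\frac12h^{-1/2}$, we see that the left hand side of \eqref{NY} for $u$ is $O(\|T^{1/2}u\|_{L^{1,q}})$. The coarea formula and Minkowski's inequality then give \eqref{NY} for test functions.
\end{proof}

Taking $q=q_n$ recovers the theorems of Naor and Young. To complete the proof of Theorem \ref{main}, it suffices to know that \eqref{NY} fails for $1\leq q<q_n$. For $n=1$, this is part of \cite[Theorem 1.1]{NY2}.

For $n\geq2$, the failure is also known, and a standard example shows it. Place $\sim2^{k(2n+2)}$ well-separated balls of radius $2^{-k}$ inside a fixed ball. Let $f_k$ be the sum of the corresponding translated and dilated copies of a fixed bump function, each multiplied by $2^{-k}$. Then $|\nabla f_k|\lesssim1$, and $\|D_hf_k\|_1\gtrsim2^{-k}$ for $h\in[c4^{-k},2c4^{-k}]$. Let $f=\sum_{k=1}^K\pm f_k$, with independent random signs. We have $\mathbb E\|\nabla f\|_1\lesssim K^{1/2}$, and $\mathbb E\|D_hf\|_1\geq\|D_hf_k\|_1$ for each $k\leq K$. So \eqref{NY} implies $K^{1/q}\lesssim K^{1/2}$, that is, $q\geq2$.

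\subsection{The case $p\to1$}

\begin{proof}[Proof of Theorem \ref{conj}]
By \cite[Theorem 1.3]{NY2}, inequality \eqref{conjIneq} holds with $(p-1)^{1/2}$ in the denominator. We may therefore assume that $\delta:=p-1\leq\kappa$. Let $F=\nabla f$, with $\|F\|_p=1$. Integrating the second estimate in Lemma \ref{basic}(d) against $\lambda^{p-2}\,d\lambda$ gives, for each $m$,
\[ \int_0^\infty\int W_{m,\ell}^{p-2}\eta_{m,\ell}^2\,dx\dl\lesssim\frac1\delta,\qquad\int_0^\infty\int W_{m,\ell}^{\delta}\,e_{m,\ell}\,dx\dl\lesssim1. \]
Since $\|W_{m,\ell}\|_p\lesssim1$, H\"older's inequality gives $\|u\|_p^2\lesssim\int W_{m,\ell}^{p-2}u^2$ for every function $u$. Apply this to each term of \eqref{split}, and use Proposition \ref{riccati} with $\gamma(s)=s^\delta$ for the first term. For $m\geq m_0$, we obtain
\[ \int_0^\infty\|v_\ell\|_p^2\dl\lesssim\frac{4^{-m}}\delta+4^m. \]
Choosing $4^m\sim\delta^{-1/2}$ bounds the right hand side by $C\delta^{-1/2}$. Finally, the second formula in \eqref{repro} gives
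\[ \frac{\|D_hf\|_p}{\sqrt h}\lesssim\int_0^\infty\min\Big\{\frac\ell{\sqrt h},\frac{\sqrt h}\ell\Big\}\|v_\ell\|_p\dl, \]
and \eqref{conjIneq} follows from Young's inequality on the multiplicative group $(0,\infty)$.
\end{proof}

\end{document}
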